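\documentclass[oneside,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{question}[definition]{Question}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\FF{\mathcal{F}}
\def\GG{\mathcal{G}}
\def\AA{\mathcal{A}}
\def\Pol{\mathcal{P}}
\def\Cc{C_c^\infty}
\def\dd{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Multiplicative functionals of the free field above two dimensions}
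\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polynomial and exponential interactions turn the planar free field into non-Gaussian Markov fields. Their Boltzmann weights are multiplicative functionals in Nelson's sense, meaning that they factorize over open covers of the space. We determine all multiplicative functionals of the free field in dimension $d\geq3$, assuming only measurability. Up to a constant factor they are exponentials of linear functionals when $d\geq4$, and of local quadratic functionals when $d=3$. More generally, for a fractional Gaussian field with covariance singularity $|x|^{-\alpha}$, $0<\alpha<d$, they are exponentials of local Wick polynomials of degree less than $d/\alpha$. It follows that for $d\geq 3$ every Markov field that is absolutely continuous with respect to the free field is Gaussian. So is every total variation limit of cutoff models, whatever their local interactions and counterterms.
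\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and scope}
The most direct way of making a new Markov field out of the free field is to reweight it. Nelson \cite{nelson-free,nelson-erice} called a positive random variable \emph{multiplicative} if, for every finite open cover of $\RR^d$, it is a product of positive factors, each determined by the field in one member of the cover. Its logarithm is then called \emph{additive}. He showed that weighting by a multiplicative functional of mean one preserves the Markov property. In the plane this is the starting point of the $P(\phi)_2$ models \cite{simon}. For $d\geq3$ the only additive functionals at hand are the affine ones and, if $d=3$, the smeared Wick square, and these lead back to Gaussian fields. The problem that we address is whether this list is complete. It turns out to be the same as asking whether a non-Gaussian Markov field can have a density with respect to the free field.

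For square-integrable additive functionals the matter has long been understood. Dobrushin and Kelbert \cite{dk1,dk2} described the local additive functionals of Gaussian generalized fields through their Wiener--It\^o expansions. Locality puts the kernels on the diagonal, and a rough field admits such kernels only in low degree. But a Boltzmann weight need not have a square-integrable logarithm, and it may vanish. The restriction to $L^2$ does lose models. In the plane the exponential interaction $\int v\,{:}e^{\gamma\phi}{:}$ with $4\pi\leq\gamma^2<8\pi$ is an additive functional of infinite variance \cite{kahane}.

Outside the $L^2$ theory the results known to us concern particular interactions. The regularized exponential interaction disappears in the limit when $d>2$ \cite{agh}. The $\Phi^4_3$ measure is singular with respect to the free field \cite{bg}, and Hairer, Kusuoka and Nagoji \cite{hkn} prove singularity for a class of singular SPDEs with polynomial nonlinearities. Such results leave room for a non-polynomial interaction, a hard constraint or an unusual renormalization to succeed where the familiar ones fail.

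We show that none does. No integrability, positivity, stationarity or approximation scheme is assumed. The argument does not use the Markov property of the reference field, so we give it for all fractional Gaussian fields with covariance singularity $|x|^{-\alpha}$, $0<\alpha<d$. Our conclusions concern measures that are not singular to the reference field. They neither imply nor follow from the triviality theorems for weak limits of lattice models, such as \cite{ad}.

\subsection{Structure of the paper and guide to the results}
Section~\ref{sec:prelim} introduces the fields and collects facts from Gaussian analysis. In Section~\ref{sec:mult} we define multiplicative functionals over an open set, along with a formally weaker notion that is closed under convergence in probability. The main result, Theorem~\ref{thm:main}, says that the two notions agree and that, over $\RR^d$, they describe exactly the constant multiples of exponentials of local Wick polynomials of degree less than $d/\alpha$.

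The proof occupies Sections~\ref{sec:grid} and~\ref{sec:exp}. It is enough to treat functionals of modulus $0$ or $1$. We resample one Gaussian coordinate in each cell of a fine grid and show that the resulting local defects have a sum tending to zero (Proposition~\ref{prop:defect}). Estimates of this kind are classical for continuous products \cite{aw,feldman}, where different cells are independent. Here they are not, and Nelson's hypercontractivity takes the place of independence. The estimate yields an approximate logarithmic derivative which is a sum of local terms, and the decay of correlations removes its higher chaoses (Proposition~\ref{prop:approx}). The free fields in $d=3$ and $d=4$ are both borderline cases, in which it matters that the total defect tends to zero and is not merely bounded.

Section~\ref{sec:consequences} draws the consequences for additive functionals, cutoff interactions and random closed sets. Finally, Section~\ref{sec:markov} is devoted to Markov fields in dimension $d\geq3$. There we prove that
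\begin{enumerate}[(1)]
\item the absolutely continuous part of any Markov field on $\RR^d$, relative to the free field, is a multiple of a Gaussian measure, and on a subdomain it obeys a linear field equation (Theorem~\ref{thm:markov});
\item a tempered stationary Markov field that is only locally absolutely continuous is a free field plus an independent constant (Corollary~\ref{cor:stationary}).
\end{enumerate}

\subsection{General notation}
Test functions are real, and random variables are complex unless the context says otherwise. We write $\langle\cdot,\cdot\rangle$ for the distributional pairing, $B(x,r)$ and $\bar B(x,r)$ for open and closed balls, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Identities between random variables hold almost surely. Constants $C$ may change from line to line, but they never depend on the scale $\eps$.

\section{Preliminaries}\label{sec:prelim}

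Fix $d\geq1$, $\alpha\in(0,d)$ and $m\geq0$. Put
$$s:=\frac{d-\alpha}2,\qquad \sigma(\xi):=(m^2+|\xi|^2)^{-s},\qquad L:=(m^2-\Delta)^s,$$
and let $N\geq1$ be the integer for which
\begin{equation}\label{eq:N}
N\alpha<d\leq(N+1)\alpha .
\end{equation}
Let $K$ and $H$ be the completions of $\Cc(\RR^d)$ for the norms given by $\|v\|_K^2=\int|\hat v|^2\sigma$ and $\|h\|_H^2=\int|\hat h|^2/\sigma$. As $\sigma$ and $1/\sigma$ are locally integrable, both are spaces of tempered distributions. They are dual to each other, and $L:H\to K$ is unitary. For open $O$, the closures of $\Cc(O)$ in these spaces are denoted $K(O)$ and $H(O)$.

Let $\mu$ be the centered Gaussian law on $\mathcal D'(\RR^d)$ under which the canonical field $\phi$ satisfies $\EE[\phi(v)^2]=\|v\|_K^2$. The \emph{free field} of mass $m$ in dimension $d\geq3$ is the case $s=1$, that is, $\alpha=d-2$. We define $\phi(v)$ for $v\in K$ by isometry and set $W(h):=\phi(Lh)$ for $h\in H$, so that $\EE[W(h)\phi(v)]=\langle h,v\rangle$. The $\sigma$-field generated by the $\phi(v)$, $v\in\Cc(O)$, is $\FF(O)$. Until Section~\ref{sec:markov} it is understood to be completed.

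The Cameron--Martin space of $\mu$ is $H$. Thus the shifts $\tau_hf:=f(\phi+h)$, $h\in H$, act on random variables and are continuous in probability, both in $f$ and in $h$. We shall use two facts about localization. Let $\chi$ be smooth, constant outside a compact set, and supported in the open set $O$.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Multiplication by $\chi$ is bounded on $H$ and on $K$, and $\chi K\subset K(O)$.
\item\label{L2} Suppose that $\chi=1$ near the complement of an open set $O'$, and that $\tau_hf=f$ for all $h$ in a dense subset of $H(O')$. Then $f$ is $\FF(O)$-measurable. If $O'=\RR^d$, then $f$ is constant.
\end{enumerate}
For \ref{L1} we may take $\chi$ compactly supported. Splitting $h\in H$ into frequencies above and below $1$ gives an element of the Sobolev space $H^s\subset H$ plus a function with bounded derivatives of all orders. This proves boundedness on $H$, and the rest follows by duality and density. In \ref{L2}, the Cameron--Martin zero--one law, applied conditionally, shows that $f$ is a function of the Gaussian variables orthogonal to $W(H(O'))$. These are the $\phi(v)$ with $v\in K$ vanishing on $O'$, and for such $v$ we have $v=\chi v\in K(O)$.

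\begin{lemma}\label{lem:scaling}
Let $\ell\geq s$ be an integer and $\eps\in(0,1]$. For $u\in\Cc(\RR^d)$,
\begin{equation}\label{eq:scaling}
\|u\|_H^2\leq C\eps^{\alpha-d}\sum_{|\beta|\leq\ell}\eps^{2|\beta|}\int|\partial^\beta u|^2 .
\end{equation}
If $|x-x'|\geq10\eps$, $v\in K(B(x,3\eps))$ and $v'\in K(B(x',3\eps))$, then
\begin{equation}\label{eq:corr}
|\EE[\phi(v)\phi(v')]|\leq C\,\eps^\alpha|x-x'|^{-\alpha}\,\|v\|_K\|v'\|_K .
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from $(m^2+|\xi|^2)^s\leq C\eps^{-2s}(1+|\eps\xi|^2)^\ell$. The covariance kernel of $\phi$ is
$$G(y)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-m^2t}(4\pi t)^{-d/2}e^{-|y|^2/4t}\,\dd t,$$
so that $|\partial^\beta G(y)|\leq C_\beta|y|^{-\alpha-|\beta|}$. Take $\chi\in\Cc(B(0,4))$ equal to $1$ on $B(0,3)$ and put
$$\kappa(y,y'):=\chi((y-x)/\eps)\,G(y-y')\,\chi((y'-x')/\eps).$$
The covariance in \eqref{eq:corr} equals $\langle\kappa,v\otimes v'\rangle$. The argument for \eqref{eq:scaling}, applied in both variables, gives $\|\kappa\|_{H\otimes H}\leq C\eps^\alpha|x-x'|^{-\alpha}$.
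\end{proof}

We write $J_n$ for the projection on the $n$-th Wiener chaos and $\Pol_r$ for the sum of the complex chaoses of $\phi$ of order at most $r$. Elements of $\bigcup_r\Pol_r$ are called \emph{polynomials}. A polynomial is a finite sum $\sum_nI_n(q_n)$ of multiple Wiener--It\^o integrals, where $I_n(v^{\otimes n})={:}\phi(v)^n{:}$. The kernel $q_n$ is a symmetric element of the complexification of $K^{\otimes n}$, hence a distribution on $(\RR^d)^n$. On polynomials, $\nabla_h$ is the derivative in the direction $h\in H$, and $\nabla_h^*:=W(h)-\nabla_h$ is its adjoint. The following facts are standard.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} (Second quantization and hypercontractivity; \cite{nelson-free}, \cite[Chapters~4 and~5]{janson}.) Let $\GG$ and $\GG'$ be subspaces of a Gaussian Hilbert space, with all correlations between them at most $\rho\leq1$ in modulus. If $X$ and $X'$ are square-integrable functions of $\GG$ and $\GG'$ respectively, then
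$$|\EE[J_nX\,\overline{J_nX'}]|\leq\rho^n\|J_nX\|_2\|J_nX'\|_2,\qquad \EE|XX'|\leq\|X\|_{1+\rho}\|X'\|_{1+\rho}.$$
On the sum of the chaoses of order at most $r$ one has $\|\cdot\|_p\leq C_{r,p}\|\cdot\|_2$ for every finite $p$.
\item\label{G2} If $\mu(A)>0$, there is $c=c(A,r)>0$ with $\EE[|\Phi|^2\one_A]\geq c\|\Phi\|_2^2$ for all $\Phi\in\Pol_r$. This follows from the Carbery--Wright inequality \cite{cw}, which gives $\mu(|\Phi|\leq t\|\Phi\|_2)\leq C_rt^{1/r}$ for $0\ne\Phi\in\Pol_r$, $r\geq1$. In particular, a polynomial that vanishes with positive probability is zero.
\item\label{G3} For orthonormal $e_j\in H$ and $\Phi_j\in\Pol_r$ one has $\|\sum_j\nabla^*_{e_j}\Phi_j\|_2^2\leq(r+1)\sum_j\|\Phi_j\|_2^2$.
\item\label{G4} For $f,w\in L^2(\mu)$ write $\nabla_hf=w$ if $\EE[f\,\nabla_h^*\Phi]=\EE[w\Phi]$ for all polynomials $\Phi$. Equivalently, a version of $f$ is locally absolutely continuous, with derivative $w$, along almost every line in the direction $h$; see \cite[Chapter~5]{bogachev}. The product and chain rules may therefore be applied line by line.
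\end{enumerate}

One more observation will serve to remove multiples of $2\pi$.

\begin{lemma}\label{lem:countable}
Let $R$ be a polynomial, $h\in H$, $\mu(A)>0$, and let $T\subset\mathbb C$ be countable. If for every real $t$ we have $\tau_{th}R-R\in T$ a.s.\ on $A$, then $\nabla_hR=0$.
\end{lemma}
\begin{proof}
We have $\tau_{th}R-R=\sum_{n\geq1}t^n\nabla_h^nR/n!$, a finite sum. By Fubini's theorem, a.s.\ on $A$ this polynomial in $t$ takes values in $T$ for almost every $t$, so it is constant. Hence $\nabla_hR=0$ on $A$, and \ref{G2} applies.
\end{proof}

\section{Multiplicative functionals and local polynomials}\label{sec:mult}

\subsection{Main notions}
We allow the factorization to be required only inside a given open set. This will be needed for fields that are just locally absolutely continuous.

\begin{definition}\label{def:mult}
Let $U\subset\RR^d$ be open and non-empty.
\begin{enumerate}[(a)]
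\item A random variable $f$ is \emph{multiplicative over $U$} if, for every open cover $\{O,O'\}$ of $\RR^d$ with $O$ relatively compact in $U$, it is the product of an $\FF(O)$-measurable and an $\FF(O')$-measurable random variable.
\item\label{def:weak} It is \emph{weakly multiplicative over $U$} if
\begin{equation}\label{eq:cross}
\tau_{h+k}f\cdot f=\tau_hf\cdot\tau_kf
\end{equation}
whenever $\bar B(x,2\eps)\subset U$, $h\in\Cc(B(x,\eps))$ and $k\in\Cc(\RR^d\setminus\bar B(x,2\eps))$.
\item A polynomial $Q$ is \emph{local over $U$} if $\nabla_h\nabla_kQ=0$ for all $h\in\Cc(U)$ and $k\in\Cc(\RR^d)$ with disjoint supports.
\end{enumerate}
When $U=\RR^d$ we omit it.
\end{definition}

Nelson's multiplicative functionals are multiplicative in this sense. We admit zeros and complex values as well. The additive form of \eqref{eq:cross} is the identity used to express the locality of smooth classical functionals in perturbative field theory; see \cite{bdlr}. In terms of kernels, $Q=\sum_nI_n(q_n)$ is local over $U$ exactly when, for every $n$,
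\begin{equation}\label{eq:diag}
\text{each point of $\supp q_n$ with one coordinate in $U$ has all its coordinates equal.}
\end{equation}

\begin{example}\label{ex:wick}
For $v\in\Cc(\RR^d)$ and $n\leq N$ the function $G^n$ is locally integrable, so the Wick power $\int v\,{:}\phi^n{:}$ exists. It is a local polynomial, with kernel $v(x_1)\delta(x_2-x_1)\cdots\delta(x_n-x_1)$.
\end{example}

\subsection{The classification}

\begin{theorem}\label{thm:main}
Let $U\subset\RR^d$ be open and non-empty, and let $f$ be a complex random variable under $\mu$. The following are equivalent.
\begin{enumerate}[(A)]
\item\label{A} $f$ is multiplicative over $U$.
\item\label{B} $f$ is weakly multiplicative over $U$.
\item\label{C} $f=e^Qf_0$, where $Q\in\Pol_N$ is local over $U$ and $\tau_hf_0=f_0$ for all $h\in\Cc(U)$.
\end{enumerate}
If $U=\RR^d$, then $f_0$ is a constant.
\end{theorem}

By Example~\ref{ex:wick} the degree $N$ cannot be lowered. The substance of the theorem is the implication \ref{B}$\Rightarrow$\ref{C}, which is proved in the next two sections. We dispose of the other assertions now.

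\begin{proof}[Proof of \ref{C}$\Rightarrow$\ref{A}$\Rightarrow$\ref{B} and of the last assertion]
The last assertion is contained in \ref{L2}. For \ref{A}$\Rightarrow$\ref{B}, factorize $f=f'f''$ with $O=B(x,2\eps)$ and $O'=\RR^d\setminus\bar B(x,\eps)$. Then $\tau_kf'=f'$ and $\tau_hf''=f''$, so both sides of \eqref{eq:cross} equal $f'\,\tau_hf'\,f''\,\tau_kf''$.

Assume \ref{C} and let $\{O,O'\}$ be a cover as in Definition~\ref{def:mult}. The set $\RR^d\setminus O'$ is compact and lies in $O$. Choose $\chi\in\Cc(O)$ equal to $1$ on an open neighbourhood $O_1$ of this set, and $\chi_1\in\Cc(O_1)$ equal to $1$ on a smaller neighbourhood. For $n\geq1$ split the kernel $q_n$ of $Q$ into $q_n':=\chi^{\otimes n}q_n$ and $q_n'':=q_n-q_n'$. By \eqref{eq:diag}, no point of $\supp q_n''$ has a coordinate in $O_1$. Hence $q_n''=(1-\chi_1)^{\otimes n}q_n''$. By \ref{L1}, $I_n(q_n')$ is $\FF(O)$-measurable and $I_n(q_n'')$ is $\FF(O')$-measurable. By \ref{L2}, applied with the cutoff $1-\chi_1$, the factor $f_0$ is $\FF(O')$-measurable too. This gives \ref{A}.
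\end{proof}

\section{Resampling on a fine grid}\label{sec:grid}

Throughout this section $f$ is weakly multiplicative over $U$, and
\begin{equation}\label{eq:unimodular}
|f|=\one_A\quad\text{for an event $A$ with }\mu(A)>0.
\end{equation}
We fix a Borel version of $f$ and a function $g\in\Cc(U)$. Constants may depend on both. Our aim is to show that the derivative of $f$ in the direction $g$ is approximately $f$ times a polynomial of degree less than $N$.

\subsection{Construction}
Choose $\eta\in\Cc(B(0,1))$ whose translates by the points of a sufficiently fine cubic lattice sum to $1$. Split this lattice into finitely many translates $\Lambda$ of a cubic lattice of spacing at least $10$. For one such $\Lambda$ and for small $\eps$, let $I$ be the set of $j\in\Lambda$ for which $B(\eps j,\eps)$ meets $\supp g$. Then $I$ has diameter at most $C/\eps$ and at most $C\eps^{-d}$ elements, and $\bar B(\eps j,2\eps)\subset U$ for $j\in I$. Put
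$$u_j:=\theta\,\eps^{-\alpha/2}\,\eta(\cdot/\eps-j)\,g,\qquad j\in I.$$
These functions have disjoint supports. By \eqref{eq:scaling} we can fix $\theta>0$, independent of $\eps$, so that
\begin{equation}\label{eq:bessel}
\Big\|\sum_jc_ju_j\Big\|_H^2\leq\frac14\sum_jc_j^2\qquad\text{for all real }(c_j).
\end{equation}
Summing over all the classes we recover $g$:
\begin{equation}\label{eq:g}
g=\theta^{-1}\eps^{\alpha/2}\sum_\Lambda\sum_{j\in I}u_j .
\end{equation}
Until Proposition~\ref{prop:approx} the class $\Lambda$ is fixed, and the dependence on $\eps$ is suppressed.

Let $M$ be the Gram matrix of the $u_j$ in $H$, so that $0\leq M\leq1/4$. Enlarge the probability space by standard Gaussian variables $\zeta_j$, independent of each other and of $\phi$, and set
$$Z_j:=W(u_j)+\sum_l\big((1-M)^{1/2}\big)_{jl}\,\zeta_l,\qquad\psi:=\phi-\sum_jZ_ju_j .$$
The $Z_j$ are independent standard Gaussian variables, with $\EE[Z_j\mid\phi]=W(u_j)$ and $\EE[Z_j\phi(v)]=\langle u_j,v\rangle$. The last identity shows that $\psi$ is independent of $(Z_j)$. We regard functions of $\phi$ as functions of $\psi$ and the $Z_j$. We write $\EE_j$ for integration, and $\partial_j$ for differentiation, in the single coordinate $Z_j$.

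Let $\GG_j$ be the Gaussian space of the variables $Y=\phi(v)+cZ_j$, where $v\in K(B(\eps j,3\eps))$ and $c\in\RR$. Since $\|u_j\|_H\leq1/2$,
\begin{equation}\label{eq:directsum}
\EE[Y^2]\geq\tfrac12(\|v\|_K^2+c^2).
\end{equation}
For $l\neq j$ the variable $Z_l$ is orthogonal to $\GG_j$. By \eqref{eq:corr} and \eqref{eq:directsum}, all correlations between $\GG_j$ and $\GG_l$ are therefore bounded by
$$\rho_{jl}:=\min\{1,C|j-l|^{-\alpha}\}.$$

Put $a_j:=\EE_jf$ and $w_j:=\EE_j[Z_jf]$. By the Cauchy--Schwarz inequality and \eqref{eq:unimodular},
\begin{equation}\label{eq:var}
|w_j|^2\leq\EE_j|f-a_j|^2=\EE_j\one_A-|a_j|^2\leq(1-|a_j|^2)\,\EE_j\one_A .
\end{equation}
Neither $a_j$ nor $w_j$ is determined by the cell $j$, but on $A$ two combinations of them are.

\begin{lemma}\label{lem:local}
There are $\GG_j$-measurable random variables $X_j$ and $b_j$, with $|b_j|^2\leq X_j\leq1$, such that
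$$X_j=1-|a_j|^2\quad\text{and}\quad b_j=\bar a_jw_j\qquad\text{on }A.$$
\end{lemma}
\begin{proof}
Call a random variable \emph{good} if it agrees on $A$ with a $\GG_j$-measurable one. Good variables form an algebra which is closed under conjugation and under limits in probability.

We first show that $R:=\bar f\,\tau_{tu_j}f$ is good for each real $t$. Let $\{k_1=0,k_2,\dots\}$ be a countable subgroup of $\Cc(\RR^d\setminus\bar B(\eps j,2\eps))$, dense in it for the norm of $H$. By \eqref{eq:cross}, $\tau_{k_n}R=R$ on the event $\{f\,\tau_{k_n}f\neq0\}$. Shifting this identity, we see that a.s.\ $\tau_{k_n}R$ has the same value for all $n$ with $\tau_{k_n}f\neq0$. Let $\tilde R$ be this common value, or $0$ if there is no such $n$. Then $\tilde R=R$ on $A$, and $\tilde R$ is invariant under every $\tau_{k_n}$. By \ref{L2} it is $\FF(B(\eps j,3\eps))$-measurable.

Now let $\gamma$ be the standard Gaussian density. For $n\in\{0,1\}$,
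$$\bar f\,\EE_j[Z_j^nf]=\int_\RR(Z_j+t)^n\gamma(Z_j+t)\,\bar f\,\tau_{tu_j}f\,\dd t .$$
The integrand is good for each $t$. As a function of $t$ with values in $L^1$ it is continuous and has integrable norm. So $\bar fa_j$ and $\bar fw_j$ are good, and hence so are $|a_j|^2$ and $\bar a_jw_j$. The required inequalities hold on $A$ by \eqref{eq:var}. Wherever they fail, redefine $X_j$ and $b_j$ to be $0$.
\end{proof}

We call $X_j$ the \emph{defect} of the cell $j$, and set $p_j:=\EE X_j$ and $S:=\sum_jX_j$. Taking expectations in \eqref{eq:var} and using Lemma~\ref{lem:local}, we get
\begin{equation}\label{eq:pj}
\|f-a_j\|_2^2\leq p_j,\qquad\|b_j\|_2^2\leq p_j .
\end{equation}

\subsection{The total defect}

\begin{proposition}\label{prop:defect}
$\EE S=\sum_jp_j\to0$ as $\eps\to0$.
\end{proposition}
\begin{proof}
We proceed in three steps.

First, $S\one_A\to0$ in probability. Repeated use of \eqref{eq:cross} gives, for real $(t_j)$,
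$$\bar f\,\tau_{\sum_jt_ju_j}f=\prod_j\big(\bar f\,\tau_{t_ju_j}f\big)\quad\text{on }A.$$
Integrating against $\prod_j\gamma(Z_j+t_j)\,\dd t_j$ we obtain $\bar f\,\EE[f\mid\psi]=\prod_j(\bar fa_j)$ on $A$. Hence
\begin{equation}\label{eq:product}
\big|\EE[f\mid\psi]\big|^2=\prod_j(1-X_j)\leq e^{-S}\quad\text{on }A.
\end{equation}
For a test function $v$, the variance of $\phi(v)-\psi(v)$ is $\sum_j\langle u_j,v\rangle^2\leq C\eps^{d-\alpha}$, which tends to $0$. The variables $e^{\ii\phi(v)}$ span a dense subspace of $L^2(\mu)$, so $\|f-\EE[f\mid\psi]\|_2\to0$. As $|f|=1$ on $A$, the claim follows from \eqref{eq:product}.

Second, for any $\GG_j$-measurable variables $X_j$ with values in $[0,1]$,
\begin{equation}\label{eq:second}
\EE[S^2]\leq C\big(\EE S+(\EE S)^2\big).
\end{equation}
For each $j$ there are boundedly many $l$ with $\rho_{jl}>1/3$, and for these we use $\EE[X_jX_l]\leq p_j$. For the other pairs write $\rho=\rho_{jl}$ and $r=|j-l|$. By \ref{G1},
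$$\EE[X_jX_l]\leq(p_jp_l)^{1/(1+\rho)}.$$
If $p_jp_l\geq r^{-4(d+1)}$, this is at most $p_jp_l\,r^{4(d+1)\rho}\leq Cp_jp_l$, because $\rho\log r$ is bounded. Otherwise it is at most $(p_jp_l)^{3/4}\leq(p_j+p_l)r^{-d-1}$. Summation gives \eqref{eq:second}.

Third, suppose that $\EE S\geq c>0$ along a sequence $\eps\to0$. For the rest of this proof multiply all the $X_j$ by $c/\EE S$. Then $\EE S=c$, the variables $S$ are bounded in $L^2$ by \eqref{eq:second}, and still $S\one_A\to0$ in probability. Consequently $\EE[S\one_A]\to0$. We shall show that on the contrary $\EE[S\one_A]\to c\mu(A)$.

Let $h\in\Cc(\RR^d)$ and $e_h:=\exp(W(h)-\frac12\|h\|_H^2)$. Let $Y_j$ be the orthogonal projection of $W(h)$ on $\GG_j$. For $v\in K(B(\eps j,3\eps))$ we may multiply $h$ by a cutoff at scale $\eps$ and use \eqref{eq:scaling}, which gives $|\langle h,v\rangle|\leq C\eps^{\alpha/2}\|v\|_K$. Since $Lh$ is a bounded function,
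$$|\EE[W(h)Z_j]|=|\langle u_j,Lh\rangle|\leq C\eps^{d-\alpha/2}\leq C\eps^{\alpha/2}.$$
By \eqref{eq:directsum} it follows that $\|Y_j\|_2\leq C\eps^{\alpha/2}$. Thus
$$R_j:=\EE[e_h\mid\GG_j]-1=\exp\big(Y_j-\tfrac12\EE[Y_j^2]\big)-1$$
satisfies $\|R_j\|_n\leq C_n\eps^{\alpha/2}$ for every $n\geq1$. For $t>0$ we have $X_j|R_j|\leq tX_j+t^{1-n}|R_j|^n$, and so
$$|\EE[Se_h]-c|\leq\sum_j\EE[X_j|R_j|]\leq tc+C_nt^{1-n}\eps^{n\alpha/2-d}.$$
Take $n>2d/\alpha$, let $\eps\to0$ and then $t\to0$. This shows that $\EE[Se_h]\to c\,\EE[e_h]$. The $e_h$ span a dense subspace of $L^2(\mu)$ and $S$ is bounded in $L^2$. Therefore $\EE[S\one_A]\to c\mu(A)>0$, a contradiction.
\end{proof}

\subsection{An approximate logarithmic derivative}
The variable $b_j$ stands in for $\nabla_{u_j}f/f$, which is not yet known to exist. The next lemma bounds the error, summed over the cells with the weight that appears in \eqref{eq:g}.

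\begin{lemma}\label{lem:ibp}
For every $r$, uniformly over $\Phi\in\Pol_r$ with $\|\Phi\|_2\leq1$,
$$\eps^{\alpha/2}\sum_j\big|\EE[f\,\nabla^*_{u_j}\Phi]-\EE[fb_j\Phi]\big|\to0\qquad\text{as }\eps\to0 .$$
\end{lemma}
\begin{proof}
Put $\Phi_j:=\Phi-\EE_j\Phi$. The expansion of $\Phi$ in Hermite polynomials of $(Z_j)$, with coefficients depending on $\psi$, has total degree at most $r$. Therefore
\begin{equation}\label{eq:hermite}
\sum_j\|\Phi_j\|_2^2\leq r,\qquad\|(Z_j-\partial_j)\Phi_j\|_2^2\leq(r+1)\|\Phi_j\|_2^2,\qquad\EE_j[(Z_j-\partial_j)\Phi_j]=0 .
\end{equation}
Since $\partial_j\Phi=\nabla_{u_j}\Phi$ and $\EE[Z_j\mid\phi]=W(u_j)$,
$$\EE[f\,\nabla_{u_j}^*\Phi]=\EE[f\,(Z_j-\partial_j)\Phi]=\EE[fZ_j\,\EE_j\Phi]+\EE[(f-a_j)(Z_j-\partial_j)\Phi_j].$$
On the other hand $fb_j=f\bar a_jw_j$, and $a_j$, $w_j$, $\EE_j\Phi$ do not depend on $Z_j$. Hence
$$\EE[fb_j\,\EE_j\Phi]=\EE[|a_j|^2w_j\,\EE_j\Phi]=\EE[|a_j|^2fZ_j\,\EE_j\Phi].$$
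As $(1-|a_j|^2)f=X_jf$, the $j$-th difference in the statement equals
$$\EE[X_jfZ_j\,\EE_j\Phi]+\EE[(f-a_j)(Z_j-\partial_j)\Phi_j]-\EE[fb_j\Phi_j].$$
By \eqref{eq:pj} and \eqref{eq:hermite}, the moduli of the last two terms sum over $j$ to at most $C(\EE S)^{1/2}$. For the first term let $q:=2d/\alpha$. By \ref{G1}, $\|Z_j\EE_j\Phi\|_q\leq C$, so H\"older's inequality bounds this term by $Cp_j^{1-1/q}$. Finally,
$$\sum_jp_j^{1-1/q}\leq|I|^{1/q}(\EE S)^{1-1/q}\leq C\eps^{-\alpha/2}(\EE S)^{1-1/q}.$$
We conclude by Proposition~\ref{prop:defect}.
\end{proof}

\begin{proposition}\label{prop:approx}
There are $\beta_\eps\in\Pol_{N-1}$ such that for every $r$
$$\sup\big\{\,|\EE[f\,\nabla_g^*\Phi]-\EE[f\beta_\eps\Phi]|:\ \Phi\in\Pol_r,\ \|\Phi\|_2\leq1\big\}\to0\qquad\text{as }\eps\to0.$$
\end{proposition}
\begin{proof}
Put $b:=\theta^{-1}\eps^{\alpha/2}\sum_jb_j$. On the enlarged Gaussian space write $b=b'+b''$, where $b''$ collects the chaoses of order at least $N$. By \ref{G1} and \eqref{eq:pj},
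$$\|b''\|_2^2\leq C\eps^\alpha\sum_{j,l}\rho_{jl}^N\sqrt{p_jp_l}\leq C\eps^\alpha\,\EE S\,\max_j\sum_l\rho_{jl}^N\leq C\eps^{(N+1)\alpha-d}\,\EE S .$$
The last step uses $N\alpha<d$ and the bound on the diameter of $I$. By \eqref{eq:N} the exponent of $\eps$ is nonnegative, so $\|b''\|_2\to0$ by Proposition~\ref{prop:defect}. Moreover $\EE[b'\mid\phi]\in\Pol_{N-1}$. Let $\beta_\eps$ be the sum of these conditional expectations over the finitely many classes $\Lambda$. The assertion follows from \eqref{eq:g} and Lemma~\ref{lem:ibp}.
\end{proof}

\section{From the logarithmic derivative to the exponential}\label{sec:exp}

So far we have no bound on the polynomials $\beta_\eps$. It comes from the uniformity in Proposition~\ref{prop:approx}, which permits a test polynomial that depends on $\eps$.

\begin{proposition}\label{prop:phase}
If $f$ is weakly multiplicative over $U$ and satisfies \eqref{eq:unimodular}, then there is a real $Q\in\Pol_N$ such that $fe^{-\ii Q}$ is invariant under $\tau_h$ for all $h\in H(U)$.
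\end{proposition}
\begin{proof}
For a polynomial $P$ and $\beta\in\Pol_{N-1}$, \ref{G1} gives
$$\big|\EE[fP|\beta|^2]-\EE[\one_A|\beta|^2]\big|\leq C\|P-\bar f\|_2\|\beta\|_2^2 .$$
By \ref{G2} we can therefore fix $P$, close to $\bar f$, and $c>0$ so that
\begin{equation}\label{eq:coercive}
\operatorname{Re}\EE[f\beta\,P\bar\beta]\geq c\|\beta\|_2^2\qquad\text{for all }\beta\in\Pol_{N-1}.
\end{equation}
The polynomials $P\bar\beta$ have bounded degree, and $\|P\bar\beta\|_2\leq C\|\beta\|_2$.

Given $g\in\Cc(U)$, take $\Phi=P\bar\beta_\eps$ in Proposition~\ref{prop:approx}. With \eqref{eq:coercive} and \ref{G3} this yields $c\|\beta_\eps\|_2^2\leq C\|\beta_\eps\|_2$ for small $\eps$. So $(\beta_\eps)$ has a weak limit point $\beta\in\Pol_{N-1}$, and $\nabla_gf=f\beta$ in the sense of \ref{G4}.

Let $(e_j)$ be an orthonormal basis of $H(U)$ lying in $\Cc(U)$. Write $\nabla_j:=\nabla_{e_j}$, and let $\beta_j\in\Pol_{N-1}$ satisfy $\nabla_jf=f\beta_j$. We need three properties of this sequence.

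First, it is square-summable. Indeed, by \eqref{eq:coercive} and \ref{G3}, with $C$ independent of $n$,
$$c\sum_{j\leq n}\|\beta_j\|_2^2\leq\operatorname{Re}\EE\Big[f\sum_{j\leq n}\nabla_j^*(P\bar\beta_j)\Big]\leq C\Big(\sum_{j\leq n}\|\beta_j\|_2^2\Big)^{1/2}.$$

Second, each $\beta_j$ is purely imaginary. The function $|f|^2=\one_A$ is locally absolutely continuous along almost every line in the direction $e_j$, hence constant along it. Its derivative is $2\,\one_A\operatorname{Re}\beta_j$, so $\operatorname{Re}\beta_j=0$ by \ref{G2}.

Third, $\nabla_l\beta_j=\nabla_j\beta_l$. We have $\nabla_l\nabla_jf=f(\beta_l\beta_j+\nabla_l\beta_j)$, and the left side is symmetric in $j$ and $l$ because $\nabla_j^*$ and $\nabla_l^*$ commute. So the identity holds on $A$, and by \ref{G2} everywhere.

It remains to integrate. The partial number operator $\mathcal N:=\sum_j\nabla_j^*\nabla_j$ is nonnegative and bounded on each $\Pol_r$, and $\nabla_l\mathcal N=(\mathcal N+1)\nabla_l$. Hence the real polynomials
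$$\Psi_j:=-\ii(1+\mathcal N)^{-1}\beta_j\in\Pol_{N-1}$$
are square-summable and satisfy $\nabla_l\Psi_j=\nabla_j\Psi_l$. By \ref{G3} the series $Q:=\sum_j\nabla_j^*\Psi_j$ converges in $\Pol_N$, and
$$\nabla_lQ=\Psi_l+\sum_j\nabla_j^*\nabla_l\Psi_j=(1+\mathcal N)\Psi_l=-\ii\beta_l .$$
Thus $\nabla_l(fe^{-\ii Q})=0$ for all $l$. So $fe^{-\ii Q}$ is invariant under shifts by the linear span of the $e_l$, and by continuity under $H(U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, \ref{B}$\Rightarrow$\ref{C}]
We may assume that $A:=\{f\neq0\}$ has positive probability. Put $F:=\log|f|$ on $A$. Each of the functionals
$$\one_Af/|f|,\qquad\one_Ae^{\ii F},\qquad\one_Ae^{\ii\sqrt2F}$$
is the composition of $f$ with a map $\mathbb C\to\mathbb C$ that preserves products. Each is therefore weakly multiplicative over $U$. Let $Q_0,Q_1,Q_2$ be the real polynomials that Proposition~\ref{prop:phase} attaches to them. For $h\in\Cc(U)$ the event $A$ is invariant under $\tau_h$, and on $A$
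$$(\tau_h-1)(F-Q_1)=2\pi n_1,\qquad(\tau_h-1)(\sqrt2F-Q_2)=2\pi n_2$$
for random integers $n_1,n_2$. Hence $(\tau_h-1)(Q_2-\sqrt2Q_1)=2\pi(\sqrt2n_1-n_2)$ on $A$. The same holds with $th$ in place of $h$, so the left side vanishes by Lemma~\ref{lem:countable}. As $\sqrt2$ is irrational, $n_1=0$. With $Q:=Q_1+\ii Q_0$, the variable $f_0:=fe^{-Q}$ is thus invariant under $\tau_h$ for all $h\in\Cc(U)$.

It remains to see that $Q$ is local over $U$. Take $h$ and $k$ as in Definition~\ref{def:mult}\ref{def:weak}. For small real $\lambda$ the event $\{f\,\tau_{\lambda k}f\neq0\}$ has positive probability. On this event \eqref{eq:cross} and the invariance of $f_0$ give
$$(\tau_{th}-1)(\tau_{\lambda k}-1)Q\in2\pi\ii\mathbb Z,\qquad t\in\RR.$$
By Lemma~\ref{lem:countable}, $\nabla_h(\tau_{\lambda k}-1)Q=0$. Differentiating at $\lambda=0$ we get $\nabla_h\nabla_kQ=0$. A partition of unity in $h$ extends this to all $h\in\Cc(U)$ and $k\in\Cc(\RR^d)$ with disjoint supports.
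\end{proof}

\section{Additive functionals, cutoffs and constraints}\label{sec:consequences}

\subsection{General fields}
Call a real random variable \emph{additive} if it is the sum of an $\FF(O)$-measurable and an $\FF(O')$-measurable variable for every open cover $\{O,O'\}$ of $\RR^d$ with $O$ bounded. For such variables square-integrability is automatic.

\begin{corollary}\label{cor:additive}
Every additive functional is a local element of $\Pol_N$. In particular this holds for each $\Psi(v)$, whenever $\Psi$ is a linear map from test functions to real random variables such that $\Psi(v)$ is $\FF(O)$-measurable for all open $O\supset\supp v$.
\end{corollary}

The second statement is a measurable, Euclidean counterpart of Epstein's theorem \cite{epstein} that the Borchers class of a free field consists of Wick polynomials.

\begin{proof}
If $F$ is additive, then $e^F=ce^Q$ by Theorem~\ref{thm:main}, so $F=\log|c|+\operatorname{Re}Q$. A partition of unity shows that $\Psi(v)$ is additive.
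\end{proof}

\begin{corollary}\label{cor:gaussian}
Let $\alpha\geq d/4$, as is the case for the free field in $d\geq3$. If $f$ is a weakly multiplicative probability density, then $f\mu$ is a Gaussian measure equivalent to $\mu$.
\end{corollary}
\begin{proof}
Here $N\leq3$, so $f=e^Q$ with $Q\in\Pol_3$ real. If the third chaos of $Q$ were not zero, $\nabla_h^3Q$ would be a non-zero constant for some $h$. Then $e^Q$ would have infinite Gaussian integral along almost every line in the direction $h$. So $Q\in\Pol_2$.

Diagonalizing the second kernel, we write $Q=c+\sum_j(c_j\xi_j+\lambda_j(\xi_j^2-1))$ for an orthonormal basis $(\xi_j)$ of the first chaos. The terms are independent, so integrability of $e^Q$ forces $\lambda_j<1/2$, and under $f\mu$ the $\xi_j$ are again independent and Gaussian. Each $\phi(v)$ is an a.s.\ convergent linear series in the $\xi_j$.
\end{proof}

\begin{corollary}\label{cor:cutoff}
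Let $r_n\to0$, and let $f_n$ be a finite product of random variables, each measurable with respect to the field in some ball of radius $r_n$. If $f_n\to f$ in probability, then $f=ce^Q$ with $c\in\mathbb C$ and $Q\in\Pol_N$ local. If $\alpha\geq d/4$ and the $f_n\mu$ are probability measures converging in total variation, then their limit is Gaussian.
\end{corollary}

This covers the weights $c_n\exp(-\int V_n(x,\phi*\chi_n(x))\,\dd x)$ with the integral over a bounded set, mollifiers $\chi_n$ of shrinking supports, and arbitrary potentials $V_n$. Dependence on derivatives of $\phi*\chi_n$ and the value $V_n=+\infty$ are allowed.

\begin{proof}
Given $h$ and $k$ with disjoint supports, for large $n$ no ball of radius $r_n$ meets both. Every factor of $f_n$ then satisfies \eqref{eq:cross}, and this identity passes to the limit. Apply Theorem~\ref{thm:main} and Corollary~\ref{cor:gaussian}.
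\end{proof}

\begin{corollary}
Let $\Sigma$ be a random closed subset of $\RR^d$ such that $\{\Sigma\cap E=\emptyset\}\in\FF(O)$ whenever $E$ is a compact subset of an open set $O$. Then $\Sigma$ is a.s.\ equal to a deterministic set.
\end{corollary}
\begin{proof}
Given an open cover $\{O,O'\}$, a compact set $E$ is the union of a compact subset of $O$ and a compact subset of $O'$. So the indicator of $\{\Sigma\cap E=\emptyset\}$ is multiplicative. By Theorem~\ref{thm:main} it is either a.s.\ zero or a.s.\ non-zero. Countably many of these events determine $\Sigma$.
\end{proof}

\subsection{The free field}
From now on $d\geq3$ and $s=1$, so that $L=m^2-\Delta$. Then $N=1$ for $d\geq4$ and $N=2$ for $d=3$. The quadratic term is identified by a kernel computation of the kind found in \cite{dk1,dk2}.

\begin{proposition}\label{prop:free}
Let $Q\in\Pol_N$ be real and local over $U$. There are real distributions $a$ and $V$ on $U$, with $V=0$ if $d\geq4$, such that for all $h\in\Cc(U)$ we have $Vh\in K(U)$ and
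\begin{equation}\label{eq:increment}
\tau_hQ-Q=\langle a,h\rangle-\phi(Vh)-\tfrac12\langle V,h^2\rangle .
\end{equation}
\end{proposition}

For $U=\RR^d$ this says that $Q=c+\phi(a)-\frac12\int V\,{:}\phi^2{:}$.

\begin{proof}
Take $a:=q_1$. Only the kernel $q=q_2$ in $d=3$ needs attention. For $\chi\in\Cc(U)$, the kernel $(\chi\otimes1)q$ belongs to $K\otimes K$ by \ref{L1}, and by \eqref{eq:diag} it has compact support in the diagonal. By the structure theorem for distributions supported in a subspace \cite[Theorem~2.3.5]{hormander}, it is a finite sum $\sum_\beta V_\beta(x)\,\partial^\beta\delta(y-x)$ with compactly supported distributions $V_\beta$. Since its norm is finite, for almost every $p\in\RR^3$
$$\int_{\RR^3}\Big|\sum_\beta\hat V_\beta(p)(\ii\xi)^\beta\Big|^2\sigma(p-\xi)\sigma(\xi)\,\dd\xi<\infty .$$
The weight is asymptotic to $|\xi|^{-4}$ at infinity, so the polynomial in $\xi$ must be constant. Thus $V_\beta=0$ for $\beta\neq0$. It follows that $q=-\frac12V(x)\delta(y-x)$ on $U\times\RR^3$ for a distribution $V$ on $U$. Then $Vh=-2q(h,\cdot)$ is an element of $K$ with compact support in $U$, so it lies in $K(U)$. Finally, $(\tau_h-1)I_2(q)=2\phi(q(h,\cdot))+\langle q,h\otimes h\rangle$.
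\end{proof}

\section{Markov fields}\label{sec:markov}

\subsection{The absolutely continuous part}
We keep $d\geq3$ and $s=1$. Let $\mu_U$ be the law of the restriction of the free field to $U$. As singular measures will now appear, the $\sigma$-fields $\FF(O)$ are no longer completed. We use the Markov property with a thick boundary, as in \cite{rozanov}, and ask for it only for balls.

\begin{definition}\label{def:markov}
A probability $\nu$ on $\mathcal D'(U)$ is \emph{Markov} if the following holds whenever $\bar B(x,2\eps)\subset U$. With $O:=B(x,2\eps)$ and $O':=U\setminus\bar B(x,\eps)$, the $\sigma$-fields $\FF(O)$ and $\FF(O')$ are conditionally independent under $\nu$ given $\FF(O\cap O')$.
\end{definition}

The property is inherited by restrictions to open subsets. Let us recall why $\mu$, and hence $\mu_U$, has it. The Gaussian variables orthogonal to $\phi(K(O\cap O'))$ are the $W(h)$ with $h\in H$ vanishing on the annulus. By \ref{L1} such an $h$ splits in $H$ into an inner and an outer part. Inner and outer parts are orthogonal, because $L$ is a differential operator. The inner parts annihilate $K(O')$ and the outer parts annihilate $K(O)$. So $\phi(K(O))$ and $\phi(K(O'))$ are conditionally uncorrelated given the annulus.

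\begin{lemma}\label{lem:density}
If $\nu$ is Markov, the density $f$ of its absolutely continuous part with respect to $\mu_U$ is weakly multiplicative over $U$.
\end{lemma}
\begin{proof}
With $O,O'$ as above put $\AA_1:=\FF(O)$, $\AA_2:=\FF(O')$ and $\AA_0:=\FF(O\cap O')$. By a partition of unity, $\AA_1\vee\AA_2=\FF(U)$. For $n\in\{0,1,2\}$ the Lebesgue decomposition on $\AA_n$ gives a $\mu_U$-null set $T_n\in\AA_n$ off which $\nu|_{\AA_n}$ has an $\AA_n$-measurable density $g_n$. We may assume that $T_0\subset T_1\cap T_2$. Below, $\EE$ refers to $\mu_U$, and quotients with denominator $0$ are read as $0$.

Let $n\in\{1,2\}$ and let $E_n\in\AA_n$ be disjoint from $T_n$. Then $\nu(E_n\cap\{g_0=0\})=0$, and testing against events of $\AA_0$ shows that
$$\nu(E_n\mid\AA_0)=\one_{T_0^c}\,\EE[g_n\one_{E_n}\mid\AA_0]/g_0\qquad\nu\text{-a.s.}$$
Using conditional independence first under $\nu$ and then under $\mu_U$, we get
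$$\nu(E_1\cap E_2)=\EE\big[\EE[g_1\one_{E_1}\mid\AA_0]\,\EE[g_2\one_{E_2}\mid\AA_0]/g_0\big]=\EE\big[\one_{E_1\cap E_2}\,g_1g_2/g_0\big].$$
The sets $E_1\cap E_2$ form a $\pi$-system generating the trace of $\FF(U)$ on the complement of the $\mu_U$-null set $T_1\cup T_2$. Hence $f=g_1\cdot(g_2/g_0)$ a.s. This factorization gives \eqref{eq:cross}, as in the proof of \ref{A}$\Rightarrow$\ref{B}.
\end{proof}

\begin{theorem}\label{thm:markov}
Let $d\geq3$, and let $\nu$ be a Markov probability on $\mathcal D'(U)$ that is not singular to $\mu_U$. Let $\nu'$ be its absolutely continuous part, normalized to have mass one.
\begin{enumerate}[(i)]
\item\label{markov:i} There are real distributions $a$ and $V$ on $U$, with $V=0$ if $d\geq4$, for which the following holds. Under $\nu'$ the variables $\phi((m^2-\Delta+V)h)$, $h\in\Cc(U)$, are well defined and jointly Gaussian, with means $\langle a,h\rangle$ and covariances $\langle(m^2-\Delta+V)h,h'\rangle$.
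\item\label{markov:ii} If $U=\RR^d$, then $\nu'$ is a Gaussian measure equivalent to $\mu$. If also $d\geq4$, it is the translate of $\mu$ by an element of $H$.
\end{enumerate}
\end{theorem}

One cannot ask in \ref{markov:i} that $\nu'$ itself be Gaussian, since the free field may be given random boundary values on $\partial U$. Nor can $\nu'$ be replaced by $\nu$. An even mixture of the laws of $\phi$ and $2\phi$ is Markov, because the two laws are mutually singular on every annulus.

\begin{proof}
By Lemma~\ref{lem:density} and Theorem~\ref{thm:main}, the density of $\nu'$ is $e^Qf_0$ as in \ref{C}. Taking moduli, we may assume that $Q$ is real. Let $a$ and $V$ be as in Proposition~\ref{prop:free}, and let $h\in\Cc(U)$. By \eqref{eq:increment} and the Cameron--Martin formula, the law of $\phi-h$ under $\nu'$ has density
\begin{equation}\label{eq:cocycle}
\exp\Big(\langle a,h\rangle-\phi((L+V)h)-\tfrac12\langle(L+V)h,h\rangle\Big)
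\end{equation}
with respect to $\nu'$. This density has mean one for every $h$, which is the Laplace transform asserted in \ref{markov:i}. Part \ref{markov:ii} follows from Corollary~\ref{cor:gaussian}. For $d\geq4$ the density is a constant times $e^{\phi(a)}$ with $a\in K$, which corresponds to translation by $L^{-1}a$.
\end{proof}

\begin{remark}
When $\nu\ll\mu_U$, Nelson's Markov property \cite{nelson-free} may be assumed instead of Definition~\ref{def:markov}. For $B=B(x,3\eps/2)$ it says that $\FF(B)$ and the germ $\sigma$-field $\AA_2$ of $U\setminus B$ are conditionally independent given the germ $\sigma$-field $\AA_0$ of $\partial B$. The free field has this property. Put $\AA_1:=\FF(B)\vee\AA_0$. Splitting a test function $v$ as $v\one_B+v\one_{U\setminus B}$ in $K$ shows that $\AA_1\vee\AA_2=\FF(U)$ up to $\mu_U$-null sets. The proof of Lemma~\ref{lem:density} then applies as it stands.
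\end{remark}

\subsection{Stationary fields}
For translation invariant fields the natural hypothesis is absolute continuity on bounded sets only.

\begin{corollary}\label{cor:stationary}
Let $d\geq3$, and let $\nu$ be a translation invariant Markov probability on $\mathcal S'(\RR^d)$. Suppose that its restriction to every ball $U$ is absolutely continuous with respect to $\mu_U$. Then $\nu$ is the law of $\phi_M+c$, where $\phi_M$ is a free field of some mass $M\geq0$ and $c$ is an independent random constant. If $M>0$ then $c$ is deterministic, and if $d\geq4$ then $M=m$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:markov} on each ball. The density \eqref{eq:cocycle} is determined by the field in any neighbourhood of $\supp h$, so it is unchanged when the ball is enlarged. By \ref{G2} it determines $Vh$ and $\langle a,h\rangle$. The pairs $(a,V)$ therefore fit together into distributions on $\RR^d$. These are translation invariant, hence constant. Since covariances are nonnegative definite, $m^2+V=M^2$ for some $M\geq0$. By Theorem~\ref{thm:markov}\ref{markov:i}, the field $(M^2-\Delta)\phi$ has under $\nu$ the law of $a+(M^2-\Delta)\phi_M$. If $M>0$, we conclude by inverting $M^2-\Delta$ on $\mathcal S'(\RR^d)$.

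If $M=0$, couple $\phi$ and $\phi_0$ so that $-\Delta(\phi-\phi_0)=a$. Being tempered, $\phi-\phi_0$ is a random polynomial on $\RR^d$. Its convolution with a test function of integral one is a polynomial of the same degree. The values of this convolution at the points of $\RR^d$ form a tight family, because $\phi$ and $\phi_0$ are each stationary. A non-constant polynomial tends to infinity in modulus along almost every ray. By Fubini's theorem, $\phi-\phi_0$ is thus a.s.\ a constant $c$.

Smooth averages of $\phi_0$ over large balls tend to $0$ in probability, so $c$ is a translation invariant function of $\phi$. Conditioned on any event of $c$ of positive probability, $\phi_0=\phi-c$ has a translation invariant law that is absolutely continuous with respect to its unconditioned law. The latter is ergodic, so the two agree. Hence $c$ is independent of $\phi_0$.
\end{proof}

The proof of Theorem~\ref{thm:main} uses $\alpha>0$ throughout, and in the logarithmic case the statement is false. We leave open the corresponding classification.

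\begin{question}
What are the additive functionals of the planar free field, when no integrability is assumed?
\end{question}

\end{document}
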